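\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\R{\mathbb R}
\def\div{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\dx{\,dx}
\def\dt{\,dt}
\def\dmu{\,d\mu}
\def\bn{\overline{\nabla}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Mean curvature in Lipschitz spacetimes]{Hypersurfaces of prescribed mean curvature in Lipschitz spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the variational problem for hypersurfaces of prescribed mean curvature $H$ in a spacetime of dimension $n+1\geq 3$ with a locally Lipschitz metric. Suppose that the weak energy condition holds up to a bounded error and that $H\in L^p$, $p>n$. We prove that every local maximizer is strictly spacelike and of class $W^{2,p}$ away from light rays without endpoints. This extends Bartnik's regularity theorem, which requires two derivatives of the metric and one of $H$. Without the energy condition the conclusion fails for $C^{1,\alpha}$ metrics, for every $\alpha<1$, even if $H=0$. In smooth four-dimensional spacetimes we also solve the Dirichlet problem for $H\in L^2_{loc}$ by hypersurfaces without light segments.
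\end{abstract}
\maketitle

\section{Introduction}\label{section:intro}

Let $S$ be a smooth manifold of dimension $n\geq 2$. Let $g$ be a continuous Lorentzian metric on $M=\R\times S$ for which the slices $\{t\}\times S$ are spacelike and $\partial_t$ is timelike and future directed. Every spacetime has this form locally. We fix a smooth Riemannian metric on $S$ with volume element $dx$, write $\Vert\cdot\Vert$ for the norm of the Riemannian product metric on $M$, and write the volume element of $g$ as $\vartheta\dt\dx$.

Let $\Omega\subset S$ be open and let $u:\Omega\to\R$ be locally Lipschitz. The graph of $u$ has the conormal $\omega_u:=dt-Du$. In expressions involving $u$, objects defined on $M$ are evaluated at $(u(x),x)$. We need the following notions, in which curves are parametrized by arclength.
\begin{enumerate}
\item[i)] The function $u$ is weakly spacelike if $g^{-1}(\omega_u,\omega_u)\leq 0$ a.e. It is strictly spacelike if $u\in C^1$ and $g^{-1}(\omega_u,\omega_u)<0$ everywhere.
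\item[ii)] A light segment of a weakly spacelike $u$ is a Lipschitz curve $\gamma:[a,b]\to\Omega$, $a<b$, whose lift $(u\circ\gamma,\gamma)$ is future directed and causal.
\item[iii)] A light ray is a curve $\gamma:(a,b)\to\Omega$ whose compact subarcs are light segments and which has no limit in $\Omega$ at either end. The union of all light rays is denoted by $K(u)$.
\end{enumerate}
The tilt and the future unit normal of the graph are
\begin{equation*}
\nu_u:=\big(-g^{-1}(\omega_u,\omega_u)\big)^{-1/2}\in(0,\infty]\quad\text{and}\quad N:=-\nu_u\,\omega_u^\sharp .
\end{equation*}
In Minkowski space $\nu_u=(1-|Du|^2)^{-1/2}$.

We say that $H:M\to\R$ is of class $L^p$ if it is continuous in $t$, measurable in $x$, and $\sup_{|t|\leq R}|H(t,\cdot)|\in L^p_{loc}(S)$ for every $R$. Let $L(t,x,\xi):=\vartheta\sqrt{-g^{-1}(dt-\xi,dt-\xi)}$ be the area integrand. For $U\subset\subset S$ we define
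\begin{equation}\label{eq:functional}
I_H(u;U):=\int_U L(u,x,Du)\dx-\int_U\int_0^{u(x)}H\vartheta\dt\dx .
\end{equation}
A weakly spacelike $u$ is a local maximizer in $\Omega$ if each point has a neighbourhood $U\subset\subset\Omega$ such that $I_H(u;U)\geq I_H(w;U)$ for all weakly spacelike $w$ that equal $u$ outside a compact subset of $U$. The formal Euler--Lagrange equation is $H_u=H$, where $H_u$ is the mean curvature of the graph. In coordinates,
\begin{equation}\label{eq:meancurvature}
H_u=\vartheta^{-1}\big(L_t-D_i[L_{\xi_i}(u,x,Du)]\big)=a^{ik}(g,Du)D_{ik}u+b(g,Du)\cdot\partial g,
\end{equation}
where $\partial g$ stands for the first derivatives of the components of $g$. The functions $a^{ik}$ and $b$ are smooth as long as $\nu_u<\infty$, and the ellipticity ratio is comparable to $\nu_u^2$. Maximizers are easy to find, and the difficulty is to show that they do not become null. This was done by Bartnik and Simon \cite{BS} in Minkowski space. After the existence theorems of Gerhardt \cite{G} and Bartnik \cite{B84} in curved spacetimes, Bartnik obtained the following general result.

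\begin{theorem}{(\cite[Section 6]{B88})}\label{th:B}
Let $g$ and $H$ be smooth and let $u$ be a local maximizer of (\ref{eq:functional}) in $\Omega$. Then $u$ is smooth and strictly spacelike, and $H_u=H$, near every point of $\Omega\setminus K(u)$.
\end{theorem}

Let us recall where the smoothness of the data enters. The proof depends on an interior bound for the tilt of smooth solutions. One chooses a time function $\tau$ such that $\{\tau\geq0\}$ meets the graph in a compact set. If $T$ is the future unit normal of the level sets of $\tau$ and $\nu=-g(N,T)$, the bound follows from the maximum principle applied to $\tau^k\nu$ for large $k$. The Laplacian of $\nu$ contains the gradient of $H$ and the Ricci tensor of $g$. Hence the bound depends on the $C^1$ norm of $H$ and on the $C^2$ norm of $g$.

Both restrictions exclude natural examples. Thin shells of matter and impulsive gravitational waves are described by metrics that are only Lipschitz. Hawking's singularity theorem \cite{CGHKS} and timelike comparison geometry \cite{BSC} have recently been extended to this class. As far as we know, no version of Theorem \ref{th:B} has been available for general metrics below $C^{1,1}$, even when $H=0$.

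As for the mean curvature, Bartnik pointed out in the introduction of \cite{B88} that data less regular than $C^1$ require new ideas; see also the discussion in \cite{MM}. Bounded data can be treated in Minkowski space \cite{BS} and by the global estimates of \cite{G}. Unbounded data are by now well understood in Minkowski space. Strict spacelikeness for $H\in L^p(\R^n)$, $p>n$, is due to Haarala \cite{H} and Bonheure and Iacopetti \cite{BI}. Light segments can end at interior points if $p<n-1$ \cite{BIMM}, and De Filippis and Mingione \cite{DM} showed, among other borderline results, that they cannot if $p\geq n-1$. In curved spacetimes Maniscalco and Mari \cite{MM} solved the Dirichlet problem with $L^2_{loc}$ data in dimension $2+1$ and left dimension $3+1$ as an open problem.

We remove both restrictions. If $g$ is locally Lipschitz, its Einstein tensor $G=\operatorname{Ric}-\frac12\operatorname{Scal}g$ is a well-defined distribution. We say that \emph{the energy density is locally bounded below} if for each open $Q\subset\subset M$ there is $\Lambda\geq0$ such that
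\begin{equation}\label{eq:WEC}
G(V,V)\geq-\Lambda\Vert V\Vert^2
\end{equation}
in the sense of distributions, for every smooth timelike vector field $V$ on an open subset of $Q$. The case $\Lambda=0$ is the weak energy condition. Every $C^{1,1}$ metric satisfies (\ref{eq:WEC}), and so does every Lipschitz solution of the vacuum equations with any cosmological constant.

The derivative $\partial g$ of a Lipschitz metric need not exist on a given graph. We proceed as is usual for geodesics of such metrics \cite{LLS}. A strictly spacelike $u\in W^{2,p}_{loc}$ is said to \emph{have mean curvature $H$} if, for a.e. $x$, the last expression in (\ref{eq:meancurvature}) equals $H$ when $\partial g$ is replaced by some element of Clarke's generalized derivative
\begin{equation}\label{eq:clarke}
\bigcap_{r>0}\overline{\operatorname{conv}}\big\{\partial g(z):\ \Vert z-(u(x),x)\Vert<r,\ g\text{ is differentiable at }z\big\}.
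\end{equation}
Wherever $g$ is $C^1$, this is the usual equation $H_u=H$. Our main theorem is the following.

\begin{theorem}\label{th:main}
Let $g$ be locally Lipschitz with energy density locally bounded below, and let $H$ be of class $L^p$, $n<p<\infty$. Let $u$ be a local maximizer of (\ref{eq:functional}) in $\Omega$. Then $K(u)$ is closed in $\Omega$. In $\Omega\setminus K(u)$ the function $u$ is strictly spacelike, belongs to $W^{2,p}_{loc}$ and has mean curvature $H$.
\end{theorem}

As a consequence, the Plateau problem is solvable in these spacetimes, and closed hypersurfaces of prescribed (in particular constant) mean curvature exist between barriers. Let $T_0$ be the future unit normal field of the slices. Its divergence $\div_gT_0\in L^\infty_{loc}(M)$ is their mean curvature.

\begin{corollary}\label{cor:existence}
Let $g$, $H$ and $p$ be as in Theorem \ref{th:main}.
\begin{enumerate}
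\item[i)] Let $\Omega\subset\subset S$ be a Lipschitz domain and let $\varphi\in C(\partial\Omega)$. Suppose that no causal curve joins two points of the graph of $\varphi$, and that the class of weakly spacelike $w\in C(\overline\Omega)$ with $w=\varphi$ on $\partial\Omega$ is non-empty and uniformly bounded. Then $I_H(\cdot\,;\Omega)$ has a maximizer in this class. Every maximizer is strictly spacelike, belongs to $W^{2,p}_{loc}(\Omega)$ and has mean curvature $H$.
\item[ii)] Let $S$ be closed, $a<b$ and $\delta>0$. Suppose that $\div_gT_0>H$ a.e. in $(a-\delta,a)\times S$ and $\div_gT_0<H$ a.e. in $(b,b+\delta)\times S$. Then there is a strictly spacelike $u\in W^{2,p}(S)$ with $a\leq u\leq b$ and mean curvature $H$.
\end{enumerate}
\end{corollary}

Condition (\ref{eq:WEC}), which is automatic in $C^{1,1}$, cannot be omitted in any larger H\"older class.

\begin{theorem}\label{th:example}
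Let $n\geq2$ and $0<\alpha<1$. There are a ball $B\subset\R^n$ centred at the origin, a metric $g$ of class $C^{1,\alpha}$ on $\R\times\overline B$ and a function $u\in C^1(\overline B)$ with the following properties. The function $u$ is the unique maximizer of the area $I_0(\cdot\,;B)$ for its boundary values. It is smooth and strictly spacelike in $\overline B\setminus\{0\}$, so that it has no light segments, but its tangent plane at $0$ is null.
\end{theorem}

For smooth metrics our estimates reach the exponent $n-1$. We use the setting of \cite{MM}, where the equation need not be variational.

\begin{theorem}\label{th:dirichlet}
Let $g$ be smooth and globally hyperbolic, with Cauchy slices orthogonal to $\partial_t$. Let $\Omega\subset\subset S$ be a domain with non-empty smooth boundary. Let $\varphi\in C^\infty(\overline\Omega)$ be strictly spacelike in $\overline\Omega$, and suppose that its graph is achronal and has a precompact domain of dependence. Let $X$ be a continuous vector field on $M$ and let $H:\R\times\Omega\to\R$ be of class $L^p$, where $\max\{2,n-1\}\leq p<\infty$. Then the problem
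\begin{equation}\label{eq:dirichlet}
H_u=H+g(X,N)\quad\text{in }\Omega,\qquad u=\varphi\quad\text{on }\partial\Omega,
\end{equation}
has a weakly spacelike weak solution $u\in C(\overline\Omega)\cap W^{2,2}_{loc}(\Omega)$ without light segments, and $\nu_u^p(1+|D^2u|^2)\in L^1_{loc}(\Omega)$. If $p>n$, then $u$ is strictly spacelike and $u\in W^{2,p}_{loc}(\Omega)$.
\end{theorem}

For $n\geq3$ the exponent is optimal by the examples of \cite{BIMM}. The case $n=3$, $p=2$ is the one asked about in \cite{MM}, where the question is reduced to two problems: (A) to exclude light segments, and (B) to prove $\nu_u\log\nu_u\in L^1_{loc}$ where there are none. Theorem \ref{th:compactness} below solves (B) in every dimension, with $\nu_u\in L^2_{loc}$, and solves (A) for sources in $L^2_{loc}(\Omega)$. The sources in \cite{MM} may also have a singular part on a compact set. In that case we only obtain that light segments continue in both directions until they reach this set or the boundary.

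Our method comes from Haarala's work \cite{H} on the Born--Infeld equation, which builds on \cite[Theorem 3.5]{BS}. There the equation for the tilt is used in weak form, so that an integration by parts removes the derivative from the datum. The tilt is then bounded in two stages. Testing the mean curvature equation with the height times a power of the tilt gives an $L^p$ bound, and a Moser iteration that loses two powers of the tilt at each step turns it into a supremum bound.

We apply this scheme to the curvature of $g$ as well as to $H$. The curvature term in the equation for $\nu$ has size $\nu^3\Vert\partial^2g\Vert$, and integrating it by parts directly costs one power of $\nu$ too many. However, it equals $\nu G(N,N)-G(N,T)$. The first part is bounded below by (\ref{eq:WEC}). The second has one power of $\nu$ less, and Freud's superpotential \cite{F} expresses it as a divergence \emph{along the hypersurface}, up to a harmless error. We localize the $L^p$ bound with Bartnik's function $\tau^k\nu$. These estimates are proved in Section \ref{section:apriori}. Theorems \ref{th:main}, \ref{th:example} and \ref{th:dirichlet} are proved in Sections \ref{section:proof}, \ref{section:example} and \ref{section:dirichlet}.

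\section{Preliminaries and notation}\label{section:preliminaries}

\subsection*{Notation}
Local arguments take place in a chart of $S$, with the Euclidean metric as the background metric. We write $D$ for derivatives in $x$, $\partial$ for derivatives in $(t,x)$, and $\Vert\cdot\Vert_{p,U}$ for the norm of $L^p(U)$. If $H$ is of class $L^p$, then $x\mapsto H(\cdot,x)$ belongs to $L^p_{loc}(S;C[-R,R])$. Hence cutting off and mollifying gives smooth functions $H_j$ such that
\begin{equation}\label{eq:Happrox}
\sup_{|t|\leq R}|H_j(t,\cdot)-H(t,\cdot)|\to0\quad\text{in }L^p_{loc},\text{ for every }R.
\end{equation}

\subsection*{Weakly spacelike graphs}
The set
\begin{equation*}
\mathcal E(t,x):=\{\xi\in T^*_xS:g^{-1}(dt-\xi,dt-\xi)\leq0\}
\end{equation*}
is a solid ellipsoid. It contains $0$ in its interior and depends continuously on $(t,x)$. In particular, weakly spacelike functions have uniformly bounded gradients while their graphs stay in a compact set. By continuity along segments, a weakly spacelike graph over a small ball that meets a given compact set has uniformly small oscillation.

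Let $F(t,x,y):=\max\{\xi(y):\xi\in\mathcal E(t,x)\}$. This function is continuous, convex and positively homogeneous in $y$, and locally comparable to $|y|$. A non-zero vector $a\partial_t+y$ is future causal if and only if $a\geq F(t,x,y)$. If $u$ is weakly spacelike and $\gamma:[a,b]\to\Omega$ is Lipschitz, mollification of $u$ gives
\begin{equation}\label{eq:length}
u(\gamma(b))-u(\gamma(a))\leq\ell_u(\gamma):=\int_a^bF(u\circ\gamma,\gamma,\gamma')\,ds .
\end{equation}
The light segments are the curves for which equality holds.

We note two consequences. First, an end of a light ray whose lift stays in a compact subset of $M$ has finite length, and hence a limit. Thus \emph{no end of a light ray stays in a compact subset of $\Omega$}. Second, along a future timelike curve the function $t-u(x)$ is strictly increasing near each of its zeros, so it vanishes at most once. Thus the graph of $u$ is achronal in $\R\times\Omega$.

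\begin{lemma}\label{lm:usc}
Let $U\subset\subset S$ be open and let $g_j\to g$ locally uniformly. Let $u_j$ be weakly spacelike in $U$ for $g_j$, and suppose that $u_j$ converges uniformly to a bounded function $u$. Then $u$ is weakly spacelike for $g$, and the area integrands satisfy
\begin{equation*}
\limsup_{j\to\infty}\int_UL_j(u_j,x,Du_j)\dx\leq\int_UL(u,x,Du)\dx .
\end{equation*}
\end{lemma}

\begin{proof}
The infimum of $(dt-\xi)(V)$ over future unit timelike vectors $V$ equals $L/\vartheta$ if $\xi\in\mathcal E$, and $-\infty$ otherwise. Let $V$ be a bounded measurable field of such vectors along the graph of $u$. Translate it in $t$ to the graph of $u_j$ and normalize it with respect to $g_j$. For large $j$ this gives fields $V_j$ that converge uniformly to $V$. Since $Du_j\to Du$ weakly$^*$ in $L^\infty$, we have
\begin{equation*}
0\leq\int_UL_j(u_j,x,Du_j)\dx\leq\int_U\vartheta_j\,\omega_{u_j}(V_j)\dx\to\int_U\vartheta\,\omega_u(V)\dx .
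\end{equation*}
Both claims follow by taking the infimum over $V$.
\end{proof}

\subsection*{Free points and time functions}
Let $u$ be weakly spacelike in $\Omega$. We call $x_0\in\Omega$ \emph{free} if no light segment starts at $x_0$, or if no light segment ends at $x_0$. The reflection $t\mapsto-t$ exchanges the two cases and preserves all our hypotheses. We may therefore always assume the first case.

\begin{lemma}\label{lm:time}
Suppose that no light segment starts at $x_0$, and let $B\subset\subset\Omega$ be a coordinate ball centred at $x_0$. Then there is $v\in C^\infty(\overline B)$ such that $u(x_0)>v(x_0)$, $u<v$ on $\partial B$, and $\tau:=t-v(x)$ has timelike gradient in a neighbourhood of the graph of $u$ over $\overline B$.
\end{lemma}

\begin{proof}
Let $B'\subset\subset\Omega$ be a slightly larger concentric ball. Let $d(x)$ be the infimum of $\ell_u(\gamma)$ over curves from $x_0$ to $x$ in $\overline{B'}$. It is attained, by the Arzel\`a--Ascoli theorem and the convexity of $F$. Hence (\ref{eq:length}) and the hypothesis give $u(x)-u(x_0)<d(x)$ for $x\neq x_0$. The function $d$ is Lipschitz and $d(x+sy)\leq d(x)+sF(u(x),x,y)+o(s)$ as $s\downarrow0$. Thus $Dd(x)\in\mathcal E(u(x),x)$ a.e.

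For small $\delta>0$ the function $u(x_0)+(1-2\delta)d-\delta$ is smaller than $u$ at $x_0$ and larger than $u$ on $\partial B$. A sufficiently fine mollification $v$ keeps these properties. Since the sets $\mathcal E$ are convex and vary continuously, it also satisfies $Dv(x)\in(1-\delta)\mathcal E(u(x),x)$ on $\overline B$. Hence $dt-Dv$ is timelike along the graph.
\end{proof}

\begin{lemma}\label{lm:rays}
Suppose that every free point has a neighbourhood that contains no light segment. Then $K(u)$ is closed in $\Omega$, contains all light segments, and $\Omega\setminus K(u)$ is the set of free points.
\end{lemma}

\begin{proof}
By hypothesis the set of free points is open and meets no light segment. In particular, it is disjoint from $K(u)$. If $x$ is not free, one light segment ends at $x$ and another starts there. Concatenate them and extend the result to a maximal curve whose compact subarcs are light segments. If one of its ends had a limit $y\in\Omega$, this end would have finite length, and $y$ would lie on a light segment. Then $y$ would not be free, and the curve could be extended past $y$. Hence the curve is a light ray and $x\in K(u)$.
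\end{proof}

\subsection*{Regularization of the metric}
Smooth approximations with narrower light cones go back to \cite{CG}. The comparison of curvatures below is a Friedrichs type argument, as in \cite{CGHKS}.

\begin{lemma}\label{lm:regularization}
Let $g$ be as in Theorem \ref{th:main}, let $B_0$ be a coordinate ball and let $Q=[-1,1]\times\overline{B_0}$. There are smooth metrics $g_\epsilon$ on $Q$ converging uniformly to $g$, and a constant $C$, such that for small $\epsilon$:
\begin{enumerate}
\item[i)] $\Vert\partial g_\epsilon\Vert\leq C$, and $\partial g_\epsilon(z)$ is an average of $\partial g$ over $B(z,\epsilon)$;
\item[ii)] every graph in $Q$ that is weakly spacelike for $g$ is weakly spacelike for $g_\epsilon$;
\item[iii)] the Einstein tensor of $g_\epsilon$ satisfies $G_\epsilon(V,V)\geq-C\Vert V\Vert^2$ for all $g_\epsilon$-timelike $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
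Let $\chi_\epsilon\geq0$ be a standard mollifier on $\R^{n+1}$ and set $g_\epsilon:=g*\chi_\epsilon+c\epsilon\,dt^2$, where $c>0$ is fixed below. Then i) is clear. Let $V\neq0$ be $g_\epsilon$-causal at $z$. Then $(g*\chi_\epsilon)(V,V)\leq0$. Since the slices are spacelike, $\Vert V\Vert\leq C_1|dt(V)|$ with $C_1$ independent of $c$ and $\epsilon$. For $z'\in B(z,2\epsilon)$ we get
\begin{equation}\label{eq:narrow}
g_{z'}(V,V)\leq\big(3\operatorname{Lip}(g)C_1^2-c\big)\epsilon\,dt(V)^2<0,
\end{equation}
if $c$ is large. In particular the cones of $g_\epsilon$ lie inside those of $g$, which gives ii).

The components of $G$ have the form $\partial_\mu\big(P^\mu(g)\,\partial g\big)+P'(g)(\partial g,\partial g)$ with smooth functions $P^\mu$ and $P'$. Therefore
\begin{equation*}
(G_\epsilon-G*\chi_\epsilon)(z)=\int\partial_\mu\chi_\epsilon(z-z')\big[P^\mu(g_\epsilon(z))-P^\mu(g(z'))\big]\partial g(z')\,dz'+O(1).
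\end{equation*}
The bracket is $O(\epsilon)$ and $\Vert\partial\chi_\epsilon\Vert_1=O(1/\epsilon)$, so the right hand side is bounded. By (\ref{eq:narrow}) we may apply (\ref{eq:WEC}) to the constant field $V$ on $B(z,2\epsilon)$. This gives $(G*\chi_\epsilon)_z(V,V)\geq-C\Vert V\Vert^2$, and iii) follows.
\end{proof}

\section{\textit{A priori} tilt estimate}\label{section:apriori}

In this section $U\subset\R^n$ is open, $g$ is smooth, and $u\in C^\infty(U)$ is strictly spacelike. We identify $U$ with the graph $\Sigma$ of $u$. Let $\tau$ be a smooth function near $\Sigma$ such that $\partial_t\tau>0$ and
\begin{equation}\label{eq:compact}
U_+:=\{x\in U:\tau(u(x),x)\geq0\}\quad\text{is compact}.
\end{equation}
Let $\rho\geq0$ be measurable and let $\Lambda\geq\max\{1,|U|\}$. We assume that on $\Sigma$
\begin{gather}
\Vert g\Vert+\Vert g^{-1}\Vert+\Vert\partial g\Vert\leq\Lambda,\qquad g(\partial_t,\partial_t)\leq-1/\Lambda,\label{eq:hypg}\\
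G(V,V)\geq-\Lambda\Vert V\Vert^2\quad\text{for all timelike }V,\label{eq:hypG}\\
|\tau|+\Vert\partial\tau\Vert+\Vert\partial^2\tau\Vert\leq\Lambda,\qquad g^{-1}(d\tau,d\tau)\leq-1/\Lambda,\label{eq:hyptau}\\
|H_u|\leq\rho+\Lambda\nu_u.\label{eq:hypH}
\end{gather}
Unless other arguments are shown, the constants $C$ and those implicit in $O(\cdot)$ and $\simeq$ depend only on $n$ and $\Lambda$. Our goal is the following estimate.

\begin{theorem}\label{th:apriori}
Let $p>n$ and let $B_R\subset U$ be a ball of radius $R$ on which $\tau\geq1/\Lambda$. Then
\begin{equation*}
\sup_{B_{R/2}}\nu_u\leq C(n,p,\Lambda,R,\Vert\rho\Vert_{p,U}).
\end{equation*}
\end{theorem}

\begin{corollary}\label{cor:W2p}
In the situation of Theorem \ref{th:apriori}, $\Vert D^2u\Vert_{p,B_{R/8}}$ is bounded in terms of the same quantities.
\end{corollary}

\begin{proof}
By Theorem \ref{th:apriori} and (\ref{eq:hypg}), the matrix $-L_{\xi\xi}$ is uniformly elliptic in $B_{R/2}$, and $Du$, $L_t$, $L_{\xi x}$ and $L_{\xi t}$ are bounded there. Differentiating (\ref{eq:meancurvature}) gives
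\begin{equation*}
D_i\big(L_{\xi_i\xi_j}D_jD_ku\big)=D_k\big(L_t-\vartheta H_u\big)-D_i\big(L_{\xi_ix_k}+L_{\xi_it}D_ku\big).
\end{equation*}
The right hand side is the divergence of a field bounded by a constant times $1+\rho$. Hence \cite[Theorem 8.24]{GT} bounds a H\"older norm of $Du$ in $B_{R/4}$. This controls the modulus of continuity of $a^{ik}(g,Du)$, and we conclude by applying \cite[Theorem 9.11]{GT} to the second form of (\ref{eq:meancurvature}).
\end{proof}

We now introduce the geometric quantities. Let $\bn$ be the connection of $g$. The symbols $\langle\cdot,\cdot\rangle$, $\nabla$, $\div$, $\Delta$ and $d\mu$, and the norms $|\cdot|$ of tensors on $\Sigma$, refer to the induced metric. For coordinate derivatives such as $Df$, $|\cdot|$ is the Euclidean norm. Let $AY:=\bn_YN$ be the shape operator, so that $H_u=\tr A$. We set
\begin{equation*}
\lambda:=\sqrt{-g^{-1}(d\tau,d\tau)},\quad T:=-\lambda^{-1}\bn\tau,\quad\nu:=-g(N,T)\geq1,\quad h:=\nu+|H_u|.
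\end{equation*}
Then $T=T^\top+\nu N$, where $T^\top$ is tangent to $\Sigma$, $|T^\top|^2=\nu^2-1$ and $\nabla\tau=-\lambda T^\top$.

The Riemannian metric $g+2T^\flat\otimes T^\flat$ and its inverse $g^{-1}+2T\otimes T$ are bounded, so this metric is comparable to the Euclidean one. Moreover $\Vert\omega_u\Vert\simeq1$, because $\omega_u$ is timelike and $\omega_u(\partial_t)=1$. It follows that, for tangent vectors $Y$ and functions $f$ on $\Sigma$,
\begin{equation}\label{eq:compare}
\begin{gathered}
\nu\simeq\Vert N\Vert\simeq\nu_u,\qquad C^{-1}|Y|\leq\Vert Y\Vert\leq C\nu|Y|,\\
d\mu\simeq\nu^{-1}dx,\qquad C^{-1}|Df|\leq|\nabla f|\leq C\nu|Df|.
\end{gathered}
\end{equation}
In particular $h\leq C\nu+\rho$. The coordinate components of the second fundamental form are $\nu_u(D_{ik}u+O(1))$, and $\Delta\tau=\tr_\Sigma\bn^2\tau+H_uN(\tau)$. Hence
\begin{equation}\label{eq:second}
\nu|D^2u|\leq C(|A|+\nu),\qquad|\Delta\tau|\leq C\nu h .
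\end{equation}

The next lemma is the restriction of Freud's identity \cite{F} to $\Sigma$.

\begin{lemma}\label{lm:freud}
There is a smooth tangent vector field $W$ on $\Sigma$ such that
\begin{equation*}
|W|\leq C\nu^2\quad\text{and}\quad|G(N,T)-\div W|\leq C\nu .
\end{equation*}
\end{lemma}

\begin{proof}
We regard the Christoffel symbols $\Gamma$ as a tensor, namely the difference between $\bn$ and the flat connection of the chart. By (\ref{eq:hypg}) and (\ref{eq:hyptau}), the tensors $\Gamma$, $T$ and $\bn T$ are bounded. With the generalized Kronecker symbol we have
\begin{equation*}
G^\mu{}_\alpha=-\tfrac14\delta^{\mu\beta\gamma}_{\alpha\kappa\iota}\,g^{\iota\sigma}R^{\kappa}{}_{\sigma\beta\gamma},\qquad R^{\kappa}{}_{\sigma\beta\gamma}=\bn_\beta\Gamma^\kappa_{\gamma\sigma}-\bn_\gamma\Gamma^\kappa_{\beta\sigma}+O(1).
\end{equation*}
Therefore
\begin{equation}\label{eq:freud}
G^\mu{}_\alpha T^\alpha=\bn_\beta\Pi^{\mu\beta}+O(1),\qquad\Pi^{\mu\beta}:=-\tfrac12\delta^{\mu\beta\gamma}_{\alpha\kappa\iota}\,T^\alpha g^{\iota\sigma}\Gamma^\kappa_{\gamma\sigma}.
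\end{equation}
The tensor $\Pi$ is bounded and antisymmetric. We lower its indices and define $W$ by $\langle W,Y\rangle:=\Pi(N,Y)$. Then $|W|\leq C\nu^2$ by (\ref{eq:compare}). In an orthonormal frame $(e_i)$ of $\Sigma$,
\begin{equation*}
\div W=\sum_i(\bn_{e_i}\Pi)(N,e_i)+\sum_i\Pi(Ae_i,e_i)+H_u\Pi(N,N).
\end{equation*}
The last two terms vanish, since $\Pi$ is antisymmetric and $A$ is symmetric. Also $(\bn_N\Pi)(N,N)=0$, so the first sum is the full trace $N_\mu\bn_\beta\Pi^{\mu\beta}$. It remains to contract (\ref{eq:freud}) with $N_\mu$.
\end{proof}

This gives a differential inequality in which the second derivatives of $g$ and the derivatives of $H_u$ occur only inside a divergence.

\begin{lemma}\label{lm:inequality}
Let $\psi:=\log\nu$ and $\delta:=1/(4n)$. There is a smooth tangent vector field $E$ with $|E|\leq Ch$ such that
\begin{equation}\label{eq:inequality}
\div(\nabla\psi+E)\geq\delta\big(|A|^2+|\nabla\psi|^2\big)-Ch^2 .
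\end{equation}
\end{lemma}

\begin{proof}
For tangent $Y$ let $\Theta Y:=(\bn_YT)^\top$, and define a tangent field $W_1$ by $\langle W_1,Y\rangle:=g(N,\bn_YT)$. By (\ref{eq:compare}), $|\Theta|+|W_1|\leq C\nu^2$. Differentiating $\nu$ and $T^\top=T-\nu N$, we find
\begin{equation}\label{eq:first}
\nabla\nu=-AT^\top-W_1,\qquad\nabla T^\top=\Theta-\nu A .
\end{equation}
Let $P:=A-H_u\operatorname{Id}$. The contracted Codazzi equation reads $(\div P)(Y)=\operatorname{Ric}(N,Y)=G(N,Y)$. Hence
\begin{equation}\label{eq:codazzi}
\div(-PT^\top)=\nu G(N,N)-G(N,T)+\nu\big(|A|^2-H_u^2\big)-\langle P,\Theta\rangle .
\end{equation}
Set $Z:=-PT^\top+W$, with $W$ from Lemma \ref{lm:freud}. By (\ref{eq:hypG}) we have $G(N,N)\geq-C\nu^2$. Thus (\ref{eq:codazzi}) and Lemma \ref{lm:freud} give
\begin{equation*}
\nu^{-1}\div Z\geq|A|^2-Ch|A|-Ch^2 .
\end{equation*}
By (\ref{eq:first}), $\nu^{-1}Z=\nabla\psi+E$, where $E:=\nu^{-1}(W_1+H_uT^\top+W)$ satisfies $|E|\leq Ch$. Consequently
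\begin{equation}\label{eq:beforekato}
\begin{aligned}
\div(\nabla\psi+E)&=\nu^{-1}\div Z-\langle\nabla\psi,\nabla\psi+E\rangle\\
&\geq|A|^2-|\nabla\psi|^2-Ch\big(|A|+|\nabla\psi|\big)-Ch^2 .
\end{aligned}
\end{equation}
As in \cite{B84}, we now use that the eigenvalues of the trace-free part of $A$ have absolute value at most $(1-1/n)^{1/2}|A|$. Together with (\ref{eq:first}) this gives
\begin{equation*}
|\nabla\psi|\leq(1-1/n)^{1/2}|A|+Ch .
\end{equation*}
By Cauchy's inequality, the right hand side of (\ref{eq:beforekato}) is at least $\frac1{2n}|A|^2-Ch^2$, and $|\nabla\psi|^2\leq|A|^2+Ch^2$. These two inequalities imply (\ref{eq:inequality}).
\end{proof}

Theorem \ref{th:apriori} is a combination of two estimates. The first is the iteration of \cite{H}, with $h$ in the place of the charge density.

\begin{theorem}\label{th:sup}
Let $p>n$ and $B_R\subset\subset U$. Then
\begin{equation*}
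\sup_{B_{R/2}}\nu\leq C(n,p,\Lambda,R,\Vert h\Vert_{p,B_R}).
\end{equation*}
\end{theorem}

\begin{proof}
Let $\sigma\geq0$ and $\eta\in C_c^\infty(B_R)$. We multiply (\ref{eq:inequality}) by $\eta^2\nu^{\sigma+1}$, integrate by parts and discard the term containing $\delta$. This gives
\begin{equation*}
\int\nu^{\sigma+1}\big\langle\nabla\psi+E,(\sigma+1)\eta^2\nabla\psi+2\eta\nabla\eta\big\rangle\dmu\leq C\int\eta^2\nu^{\sigma+1}h^2\dmu .
\end{equation*}
By Cauchy's inequality,
\begin{equation*}
\int\eta^2\nu^{\sigma+1}|\nabla\psi|^2\dmu\leq C\int\nu^{\sigma+1}\big(\eta^2h^2+|\nabla\eta|^2\big)\dmu,
\end{equation*}
with $C$ independent of $\sigma$. Using (\ref{eq:compare}) and $1\leq\nu\leq h$, we obtain
\begin{equation}\label{eq:caccioppoli}
\int\big|D(\eta\nu^{\sigma/2})\big|^2\dx\leq C(1+\sigma)^2\int\nu^\sigma h^2\big(\eta^2+|D\eta|^2\big)\dx .
\end{equation}

Let $\alpha:=p/(p-2)$. Let $\chi:=n/(n-2)$ if $n\geq3$ and $\chi:=2\alpha$ if $n=2$. Since $p>n$, we have $\beta:=\chi/\alpha>1$. Let $B^j$ be the concentric ball of radius $(1+2^{-j})R/2$. Choose $\eta\in C_c^\infty(B^j)$ with $0\leq\eta\leq1$, $\eta=1$ on $B^{j+1}$ and $|D\eta|\leq2^{j+3}/R$. The Sobolev inequality, (\ref{eq:caccioppoli}) and H\"older's inequality give
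\begin{equation*}
\Vert\nu^\sigma\Vert_{\chi,B^{j+1}}\leq C_14^j(1+\sigma)^2\Vert h\Vert^2_{p,B_R}\Vert\nu^\sigma\Vert_{\alpha,B^j},
\end{equation*}
where $C_1=C_1(n,p,\Lambda,R)$. We take $\sigma=\sigma_j:=(p-2)\beta^j$ and write $M_j:=\Vert\nu\Vert_{p\beta^j,B^j}$. Then
\begin{equation*}
M_{j+1}\leq\big(C_14^j(1+\sigma_j)^2\Vert h\Vert^2_{p,B_R}\big)^{1/\sigma_j}M_j .
\end{equation*}
Since $\sum_j(1+j)/\sigma_j<\infty$ and $M_0\leq\Vert h\Vert_{p,B_R}$, the claim follows as $j\to\infty$.
\end{proof}

The second estimate bounds $\nu$ in $L^p$. It holds for all $p\geq2$.

\begin{theorem}\label{th:integrability}
Let $p\geq2$. There are constants $m$ and $C_p$, depending only on $n$, $p$ and $\Lambda$, such that
\begin{equation*}
\int_{U_+}\tau^m\nu^p\big(1+|D^2u|^2\big)\dx\leq C_p\int_{U_+}(1+\rho^p)\dx .
\end{equation*}
\end{theorem}

\begin{proof}
Let $s:=p-1\geq1$ and let $k\geq4/\delta$ be a constant to be chosen. On $\{\tau>0\}$ we define
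\begin{equation*}
f:=\psi+k\log\tau,\qquad\zeta:=k\tau^{-1}\nabla\tau,\qquad\Phi:=e^{sf}=(\tau^k\nu)^s .
\end{equation*}
Then $\nabla f=\nabla\psi+\zeta$ and $\nabla\Phi=s\Phi\nabla f$. By (\ref{eq:compact}), the extensions of $\Phi$ and $\Phi\zeta$ by zero are of class $C^1$ and have compact support. All integrals below are taken over $\{\tau>0\}$.

Testing (\ref{eq:inequality}) with $\Phi$ gives
\begin{equation}\label{eq:test1}
\delta\int\Phi\big(|A|^2+|\nabla\psi|^2\big)\dmu+s\int\Phi\langle\nabla\psi+E,\nabla f\rangle\dmu\leq C\int\Phi h^2\dmu .
\end{equation}
Since $\int\div(\Phi\zeta)\dmu=0$, we also have, by (\ref{eq:second}),
\begin{equation}\label{eq:test2}
s\int\Phi\langle\zeta,\nabla f\rangle\dmu=\int\Phi\Big(\frac{|\zeta|^2}{k}-\frac{k\Delta\tau}{\tau}\Big)\dmu\leq\int\Phi\Big(\frac\delta4|\zeta|^2+\frac{Ck\nu h}{\tau}\Big)\dmu .
\end{equation}
We add (\ref{eq:test1}) and (\ref{eq:test2}) and use $|\langle E,\nabla f\rangle|\leq\frac12|\nabla f|^2+Ch^2$. The result is
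\begin{equation*}
\int\Phi\Big(\delta|A|^2+\delta|\nabla\psi|^2+\frac s2|\nabla f|^2\Big)\dmu\leq\int\Phi\Big(\frac\delta4|\zeta|^2+\frac{Ck\nu h}{\tau}+Csh^2\Big)\dmu .
\end{equation*}
Since $\zeta=\nabla f-\nabla\psi$ and $s/2\geq\delta$, we have $\delta|\nabla\psi|^2+\frac s2|\nabla f|^2\geq\frac\delta2|\zeta|^2$. Moreover
\begin{equation*}
|\zeta|^2=\frac{k^2\lambda^2(\nu^2-1)}{\tau^2}\geq\frac{k^2(\nu^2-1)}{\Lambda\tau^2}.
\end{equation*}
Applying Cauchy's inequality to $k\nu h/\tau$, and then using $h\leq C\nu+\rho$, we arrive at
\begin{equation}\label{eq:absorb}
\int\Phi\Big(|A|^2+\frac{k^2\nu^2}{\tau^2}\Big)\dmu\leq C_2\int\Phi\Big(s\nu^2+s\rho^2+\frac{k^2}{\tau^2}\Big)\dmu,
\end{equation}
where $C_2=C_2(n,\Lambda)$ does not depend on $k$ or $s$.

We now fix $k$ so large that $k^2\geq2C_2s\Lambda^2$. As $\tau\leq\Lambda$, the first term on the right of (\ref{eq:absorb}) can be absorbed. With $m:=ks$ and $d\mu\simeq\nu^{-1}dx$ we get
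\begin{equation*}
\int\tau^{m-2}\nu^{p-2}\big(\tau^2|A|^2+\nu^2\big)\dx\leq C_p\int\tau^{m-2}\nu^{p-2}(1+\rho^2)\dx .
\end{equation*}
By Young's inequality, the right hand side is at most
\begin{equation*}
\frac12\int\tau^{m-2}\nu^p\dx+C_p\int(1+\rho^p)\dx .
\end{equation*}
The first of these terms is finite and is absorbed as well. The claim now follows from (\ref{eq:second}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:apriori}]
We have $B_R\subset U_+$, and hence $B_R\subset\subset U$. Since $\tau\geq1/\Lambda$ on $B_R$, Theorem \ref{th:integrability} bounds $\Vert\nu\Vert_{p,B_R}$, and therefore $\Vert h\Vert_{p,B_R}$. We conclude by Theorem \ref{th:sup} and (\ref{eq:compare}).
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{section:proof}

Maximizers need not be unique, so we add a penalty that singles out the given one. We then approximate it by maximizers of smooth problems and apply the estimates of Section \ref{section:apriori} to these.

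\begin{proof}[Proof of Theorem \ref{th:main}]
A strictly spacelike function has no light segments. By Lemma \ref{lm:rays} it is therefore enough to show that, near each free point $x_0$, the function $u$ is strictly spacelike, is of class $W^{2,p}$ and has mean curvature $H$. We may assume that no light segment starts at $x_0$ and that $u(x_0)=0$.

\textit{Step 1.} We construct the approximations. Let $g_j$ be the metrics of Lemma \ref{lm:regularization} for a ball $B_0$ centred at $x_0$ and a sequence $\epsilon_j\to0$. Let $B\subset\subset B_0$ be a small concentric ball. Let $\mathcal Y$ and $\mathcal Y_j$ be the classes of functions in $C(\overline B)$ that equal $u$ on $\partial B$ and are weakly spacelike for $g$ and $g_j$, respectively. If $B$ is small enough, then $u$ maximizes $I_H(\cdot\,;B)$ in $\mathcal Y$, and the functions in all these classes are uniformly Lipschitz and bounded by $1/2$.

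Let $H_j$ be as in (\ref{eq:Happrox}) and let $\varphi_j$ be smooth functions converging uniformly to $u$ on $\overline B$. We set
\begin{equation*}
\tilde H(t,x):=H(t,x)+t-u(x),\qquad\tilde H_j(t,x):=H_j(t,x)+t-\varphi_j(x).
\end{equation*}
For $w\in\mathcal Y$ we have
\begin{equation*}
I_{\tilde H}(w;B)-I_{\tilde H}(u;B)=I_H(w;B)-I_H(u;B)-\int_B\int_{u(x)}^{w(x)}(t-u(x))\vartheta\dt\dx .
\end{equation*}
The last integral is positive unless $w=u$. Thus $u$ is the only maximizer of $I_{\tilde H}$ in $\mathcal Y$.

Let $I^j$ be the functional (\ref{eq:functional}) on $B$ for the data $g_j$ and $\tilde H_j$. By Lemma \ref{lm:regularization} ii), $u\in\mathcal Y_j$. By the Arzel\`a--Ascoli theorem and Lemma \ref{lm:usc}, $I^j$ has a maximizer $u_j\in\mathcal Y_j$. If a subsequence of $(u_j)$ converges uniformly to $w$, then Lemma \ref{lm:usc} and (\ref{eq:Happrox}) show that $w\in\mathcal Y$ and, along this subsequence,
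\begin{equation*}
I_{\tilde H}(w;B)\geq\limsup I^j(u_j)\geq\lim I^j(u)=I_{\tilde H}(u;B).
\end{equation*}
Hence $w=u$. It follows that $u_j\to u$ uniformly on $\overline B$.

\textit{Step 2.} We estimate $u_j$ near $x_0$. Let $v$ and $\tau=t-v$ be given by Lemma \ref{lm:time}. For large $j$, the gradient of $\tau$ is uniformly $g_j$-timelike along the graph of $u_j$, and the set $\{u_j\geq v\}$ is a compact subset of $B$. Moreover, $u_j-v$ is bounded below by a fixed positive constant on a fixed ball $B_R$ centred at $x_0$.

The function $u_j-v$ increases along every light ray of $u_j$. If such a ray met $\{u_j\geq v\}$, its future end would stay in this compact set, which is impossible. By Theorem \ref{th:B}, applied in $(-1,1)\times B$, the function $u_j$ is therefore smooth and strictly spacelike in an open set $U_j$ with $\{u_j\geq v\}\subset U_j\subset B$, and there
\begin{equation}\label{eq:approxequation}
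a^{ik}(g_j,Du_j)D_{ik}u_j+b(g_j,Du_j)\cdot\partial g_j=\tilde H_j(u_j(x),x).
\end{equation}
By Lemma \ref{lm:regularization}, conditions (\ref{eq:compact})--(\ref{eq:hypH}) hold in $U_j$ with $\Lambda$ independent of $j$ and with $\rho_j:=\sup_{|t|\leq1}|\tilde H_j(t,\cdot)|$. These functions are bounded in $L^p(B)$. By Theorem \ref{th:apriori} and Corollary \ref{cor:W2p}, the tilts of $u_j$ are uniformly bounded in $B':=B_{R/8}$, and $(u_j)$ is bounded in $W^{2,p}(B')$. Hence $u_j\to u$ weakly in $W^{2,p}(B')$ and strongly in $C^1(\overline{B'})$. In particular, $u\in W^{2,p}(B')$ and $u$ is strictly spacelike in $B'$.

\textit{Step 3.} We pass to the limit in (\ref{eq:approxequation}). The coefficients $a^{ik}$ and $b$ converge uniformly in $B'$, and the right hand side converges in $L^p$ to $H(u(x),x)$. Along a subsequence, the functions $P_j(x):=\partial g_j(u_j(x),x)$ converge weakly in $L^2(B')$ to some $P$. Thus
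\begin{equation*}
a^{ik}(g,Du)D_{ik}u+b(g,Du)\cdot P=H\quad\text{a.e. in }B'.
\end{equation*}
Fix $r>0$ and let $\mathcal C_r(x)$ be the closed convex hull appearing in (\ref{eq:clarke}). By Lemma \ref{lm:regularization} i), $P_j(x)\in\mathcal C_r(x)$ for all $x\in B'$ when $j$ is large. The functions in $L^2(B')$ with this property a.e. form a closed convex set, which is therefore weakly closed. Hence $P(x)\in\mathcal C_r(x)$ a.e. Letting $r\to0$ along a sequence, we see that $u$ has mean curvature $H$ in $B'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:existence}]
i) The admissible functions are uniformly Lipschitz, so a maximizer $u$ exists by Lemma \ref{lm:usc}. A light ray of a maximizer would have finite length and two endpoints on $\partial\Omega$. Its lift would be a causal curve joining two points of the graph of $\varphi$. Thus $K(u)=\emptyset$, and Theorem \ref{th:main} applies.

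ii) By Lemma \ref{lm:usc}, there is a maximizer $u$ of $I_H(\cdot\,;S)$ among weakly spacelike functions with values in $[a-\delta,b+\delta]$. The function $w:=\min\{u,b\}$ is admissible. We have $L(u,x,Du)\leq\vartheta\,\omega_u(T_0)$, with equality for constant functions. The right hand side is the flux density of $T_0$ through the graph. The divergence theorem for the Lipschitz field $T_0$ therefore gives
\begin{equation*}
0\leq I_H(u;S)-I_H(w;S)\leq\int_{\{b<t<u(x)\}}(\div_gT_0-H)\vartheta\dt\dx .
\end{equation*}
This forces $u\leq b$. Comparing with $\max\{u,a\}$ in the same way, we get $u\geq a$. The constraint is thus inactive for competitors that differ from $u$ only in a small ball, and $u$ is a local maximizer in $S$. Since $S$ is compact, there are no light rays, and we conclude by Theorem \ref{th:main}.
\end{proof}

\section{Proof of Theorem \ref{th:example}}\label{section:example}

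We use stationary metrics
\begin{equation}\label{eq:stationary}
g=-(dt-\beta)^2+|dx|^2,
\end{equation}
where $\beta$ is a $1$-form on a ball in $\R^n$ with $|\beta|<1$. Their area integrand is $L=\sqrt{1-|\xi-\beta|^2}$. We first construct a divergence free field that blows up at one point, and then choose $\beta$ so that this field calibrates a graph. Vectors and $1$-forms on $\R^n$ are identified.

\begin{proof}[Proof of Theorem \ref{th:example}]
We may assume that $\alpha=1-2/(2m+1)$ for an integer $m\geq1$.

\textit{Step 1.} We construct the field. Write $x=(s,y)\in\R\times\R^{n-1}$ and let
\begin{equation*}
\Psi(s,z):=(s,r^{2m}z),\qquad r:=(s^2+|z|^2)^{1/2}.
\end{equation*}
This is a smooth homeomorphism of $\R^n$. Away from the origin it is a diffeomorphism with Jacobian $J=r^{2m(n-1)}(1+2m|z|^2/r^2)$. From now on we regard $r$ and $J$ as functions of $x=\Psi(s,z)$. We have $\partial_s\Psi=(1,\theta)$, where $\theta:=2ms\,y/r^2$. Let $Y:=(1,\theta)/J$. By a change of variables, $Y\in L^1_{loc}(\R^n)$ and
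\begin{equation}\label{eq:divfree}
\int Y\cdot D\eta\dx=\int\partial_s(\eta\circ\Psi)\,ds\,dz=0
\end{equation}
for every compactly supported Lipschitz function $\eta$. Define
\begin{equation*}
\varpi:=\frac{Y}{\sqrt{1+|Y|^2}}=\kappa\,(ds+\theta\cdot dy),\qquad\kappa:=\big(1+|\theta|^2+J^2\big)^{-1/2}.
\end{equation*}
Away from the origin, $\varpi$ is smooth and $|\varpi|<1$. Since $\theta$ and $J$ are $O(r^{2m})$ near the origin, $\varpi$ extends continuously with $\varpi(0)=ds$.

\textit{Step 2.} We show that $d\varpi\in C^{0,\alpha}$ near the origin. Under the dilations $(s,y)\mapsto(cs,c^{2m+1}y)$, the functions $r$, $\theta$ and $J$ are homogeneous of degrees $1$, $2m$ and $2m(n-1)$. A function that is smooth away from the origin and homogeneous of degree $l$ is $O(r^l)$. The derivative $\partial_s$ lowers the degree by $1$, and $\partial_{y_i}$ lowers it by $2m+1$. In particular $|D\varpi|\leq C/r\leq C/|x|$ near the origin. Thus $\varpi\in W^{1,1}_{loc}$, and $d\varpi$ can be computed pointwise.

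Since $r$ depends only on $s$ and $|y|$, the matrix $\partial_{y_i}\theta_k$ is symmetric. Therefore
\begin{equation*}
d\varpi=-\tfrac12\kappa^3\,d\big(|\theta|^2+J^2\big)\wedge(ds+\theta\cdot dy)+\kappa\,ds\wedge(\partial_s\theta\cdot dy).
\end{equation*}
Each coefficient is a finite sum of products of a power of $\kappa$ with a homogeneous function of degree at least $2m-1$. Also $|D\kappa|\leq Cr^{2m-1}$ near the origin. Since $|y|\leq r^{2m+1}$, we obtain there
\begin{equation*}
|d\varpi|\leq Cr^{2m-1},\qquad|\partial_sd\varpi|\leq C,\qquad|\partial_{y_i}d\varpi|\leq Cr^{-2}\leq C|y_i|^{\alpha-1}.
\end{equation*}
Integration along coordinate lines gives $d\varpi\in C^{0,\alpha}$.

\textit{Step 3.} We define $g$ and $u$. Let $\eta_0\in C_c^\infty(\R^n)$ equal $1$ near the origin. The $2$-form $d(\eta_0\varpi)$ is closed, compactly supported, of class $C^{0,\alpha}$, and smooth away from the origin. Let $\beta_0$ be the codifferential of its Newtonian potential, with the sign for which $d\beta_0=d(\eta_0\varpi)$. By \cite[Chapter 4]{GT}, $\beta_0\in C^{1,\alpha}_{loc}$, and $\beta_0$ is smooth away from the origin. Set $\beta:=\beta_0(0)-\beta_0$. Choose a ball $B$ centred at the origin such that $\eta_0=1$ and $|\beta|<1$ near $\overline B$, and define $g$ by (\ref{eq:stationary}).

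The form $\varpi+\beta$ is continuous and closed near $\overline B$. Hence it equals $Du$ for some $u\in C^1(\overline B)$. Since $Du-\beta=\varpi$, the function $u$ is smooth and strictly spacelike except at the origin, where its tangent plane is null.

Let $w\in C(\overline B)$ be weakly spacelike with $w=u$ on $\partial B$. We have $Y=\varpi/\sqrt{1-|\varpi|^2}$, so strict concavity gives
\begin{equation*}
\sqrt{1-|Dw-\beta|^2}\leq\sqrt{1-|\varpi|^2}-Y\cdot D(w-u)\quad\text{a.e. in }B,
\end{equation*}
with equality only where $Dw=Du$. Integrating and using (\ref{eq:divfree}), we find $I_0(w;B)<I_0(u;B)$ unless $w=u$.
\end{proof}

\section{Proof of Theorem \ref{th:dirichlet}}\label{section:dirichlet}

In this section $g$ is smooth, so that (\ref{eq:hypg}) and (\ref{eq:hypG}) hold on compact subsets of any chart. For $p\leq n$ we have no supremum bound, and light segments are excluded by the following lemma instead. In Minkowski space it is due to De Filippis and Mingione \cite{DM}.

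\begin{lemma}\label{lm:nosegments}
Let $u$ be weakly spacelike in an open set $U\subset S$. If $\nu_u\in L^{n-1}_{loc}(U)$, then $U$ contains no light segment.
\end{lemma}

\begin{proof}
Suppose that there is one. Its lift is a causal curve in an achronal set, and hence a null geodesic up to parametrization \cite[Section 4.5]{HE}. We shorten it so that it lies in a convex normal neighbourhood contained in $\R\times U$, and denote its past and future endpoints by $z_-$ and $z_+$. We choose coordinates $x=(s,y)\in\R\times\R^{n-1}$ in which the segment lies in $\{y=0\}$, with $s$ increasing along it. Let $I$ be a non-degenerate compact interval in the interior of the range of $s$.

Near $I\times\{0\}$, the future light cone of $z_-$ and the past light cone of $z_+$ are the graphs of smooth weakly spacelike functions $v^+$ and $v^-$. By achronality $v^-\leq u\leq v^+$, and equality holds for $y=0$. The smooth non-negative function $v^+-v^-$ vanishes to second order on $\{y=0\}$. Hence
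\begin{equation}\label{eq:pinch}
|u-v^+|\leq C|y|^2\quad\text{for }s\in I\text{ and small }y.
\end{equation}
Let $f(t,x):=F(t,x,\partial_s)$. This is the positive root of the quadratic polynomial $a\mapsto g(a\partial_t+\partial_s,a\partial_t+\partial_s)$, and it is smooth. The smooth function $f(v^+,x)-\partial_sv^+$ is non-negative and vanishes for $y=0$, so it is at most $C|y|^2$. Together with (\ref{eq:pinch}) this gives
\begin{equation*}
\int_I\big(f(u,x)-\partial_su\big)\,ds\leq C|y|^2 .
\end{equation*}
The vector $Y=\partial_su\,\partial_t+\partial_s$ is tangent to the graph of $u$. By the pointwise inequalities (\ref{eq:compare}), with $\tau=t$, we have a.e.
\begin{equation*}
\nu_u^{-2}\leq Cg(Y,Y)\leq C\big(f(u,x)-\partial_su\big).
\end{equation*}
Jensen's inequality now yields $\int_I\nu_u^{n-1}\,ds\geq C^{-1}|y|^{1-n}$ for a.e. small $y$. This is not integrable near $0\in\R^{n-1}$, a contradiction.
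\end{proof}

\begin{theorem}\label{th:compactness}
Let $p\geq2$ and let $\Omega\subset S$ be open. Let $u_j\in C^\infty(\Omega)$ be strictly spacelike and converge locally uniformly to $u$. Suppose that $|H_{u_j}|\leq\rho_j+\Lambda\nu_{u_j}$, where $\Lambda$ is a constant and $(\rho_j)$ is bounded in $L^p_{loc}(\Omega)$.
\begin{enumerate}
\item[i)] Every free point of $u$ has a neighbourhood in which $\nu_{u_j}^p(1+|D^2u_j|^2)$ is bounded in $L^1$, $u\in W^{2,2}$, and $\nu_u^p(1+|D^2u|^2)\in L^1$. If $p>n$, then $u$ is also strictly spacelike and of class $W^{2,p}$ there.
\item[ii)] If $p\geq n-1$, then $K(u)$ is closed in $\Omega$ and contains all light segments, and every point of $\Omega\setminus K(u)$ is free.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lm:usc}, $u$ is weakly spacelike. Let $x_0$ be a free point, and take $B$ and $\tau$ from Lemma \ref{lm:time}. For large $j$, the functions $u_j$ satisfy (\ref{eq:compact})--(\ref{eq:hypH}) in $B$ with uniform constants. On their graphs over a fixed ball $B'$ centred at $x_0$, the function $\tau$ is bounded below by a positive constant. Theorem \ref{th:integrability} gives the stated bound in $L^1(B')$.

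In particular $u_j\to u$ weakly in $W^{2,2}(B')$ and, along a subsequence, $Du_j\to Du$ a.e. By Fatou's lemma, $\nu_u\in L^p(B')$. For each $l>0$, the functions $\min\{\nu_{u_j},l\}^{p/2}D^2u_j$ converge weakly in $L^2(B')$ to $\min\{\nu_u,l\}^{p/2}D^2u$. Letting $l\to\infty$, we get $\nu_u^p|D^2u|^2\in L^1(B')$. For $p>n$ we apply Theorem \ref{th:apriori} and Corollary \ref{cor:W2p} in a smaller ball. This proves i). Claim ii) follows from i), Lemma \ref{lm:nosegments} and Lemma \ref{lm:rays}.
\end{proof}

By a weak solution of the equation in (\ref{eq:dirichlet}) we mean a weakly spacelike $u$ such that $\nu_u\in L^1_{loc}(\Omega)$ and
\begin{equation}\label{eq:weak}
\int_\Omega\big(L_\xi\cdot D\eta+L_t\,\eta\big)\dx=\int_\Omega\big(H+g(X,N)\big)\eta\,\vartheta\dx\quad\text{for all }\eta\in C_c^1(\Omega).
\end{equation}
The integrals make sense, since $L_\xi$, $L_t$ and $N$ are locally bounded by $C\nu_u$.

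\begin{proof}[Proof of Theorem \ref{th:dirichlet}]
Let $Q$ be the closure of the domain of dependence of the graph of $\varphi$. Let $H_j\in C^\infty(M)$ satisfy (\ref{eq:Happrox}) in $\Omega$, and let $X_j$ be smooth vector fields converging to $X$ uniformly on $Q$. We use Bartnik's existence theorem \cite[Theorem 4.1]{B88}; see also \cite[Section 1]{MM}. Under our assumptions on $g$ and $\varphi$, it gives for the smooth data $H_j$ and $X_j$ a solution $u_j\in C^\infty(\Omega)\cap C(\overline\Omega)$ of (\ref{eq:dirichlet}) that is strictly spacelike in $\Omega$ and whose graph lies in $Q$. These functions are uniformly Lipschitz. Hence a subsequence converges uniformly to a weakly spacelike $u$ with $u=\varphi$ on $\partial\Omega$.

We claim that $K(u)=\emptyset$. A light ray of $u$ would have two endpoints on $\partial\Omega$. Its lift would be a causal curve in $\R\times\overline\Omega$ on which $t-\varphi(x)$ vanishes twice. But $\varphi$ is strictly spacelike in $\overline\Omega$, so $t-\varphi(x)$ is strictly increasing along the curve near each of its zeros. It can therefore vanish only once, and the claim follows.

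By Theorem \ref{th:compactness}, $u$ has no light segments and has the stated regularity. Moreover, $(\nu_{u_j})$ is bounded in $L^2_{loc}(\Omega)$ and, along a subsequence, $Du_j\to Du$ a.e. Since $\nu_u<\infty$ a.e., the quantities $L_\xi$, $L_t$ and $N$ of $u_j$ converge a.e. to those of $u$. They are bounded in $L^2_{loc}$, so they converge in $L^1_{loc}$ by Vitali's theorem. Finally, $H_j(u_j(x),x)\to H(u(x),x)$ in $L^p_{loc}(\Omega)$. We may thus pass to the limit in (\ref{eq:weak}), and $u$ is a weak solution.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B84}\textsc{Bartnik, R.}, \emph{Existence of maximal surfaces in asymptotically flat spacetimes.} Commun. Math. Phys. \textbf{94} (1984), 155--175.

\bibitem{B88}\textsc{Bartnik, R.}, \emph{Regularity of variational maximal surfaces.} Acta Math. \textbf{161} (1988), 145--181.

\bibitem{BS}\textsc{Bartnik, R. and Simon, L.}, \emph{Spacelike hypersurfaces with prescribed boundary values and mean curvature.} Commun. Math. Phys. \textbf{87} (1982), 131--152.

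\bibitem{BI}\textsc{Bonheure, D. and Iacopetti, A.}, \emph{A sharp gradient estimate and $W^{2,q}$ regularity for the prescribed mean curvature equation in the Lorentz--Minkowski space.} Arch. Ration. Mech. Anal. \textbf{247} (2023); arXiv:2101.08594.

\bibitem{BSC}\textsc{Braun, M. and S\'alamo Candal, M.}, \emph{Comparison theory for Lipschitz spacetimes.} arXiv:2603.24195 (2026).

\bibitem{BIMM}\textsc{Byeon, J., Ikoma, N., Malchiodi, A. and Mari, L.}, \emph{Existence and regularity for prescribed Lorentzian mean curvature hypersurfaces, and the Born--Infeld model.} Ann. PDE \textbf{10} (2024); arXiv:2112.11283.

\bibitem{CGHKS}\textsc{Calisti, M., Graf, M., Hafemann, E., Kunzinger, M. and Steinbauer, R.}, \emph{Hawking's singularity theorem for Lipschitz Lorentzian metrics.} Commun. Math. Phys. \textbf{406} (2025).

\bibitem{CG}\textsc{Chru\'sciel, P. T. and Grant, J. D. E.}, \emph{On Lorentzian causality with continuous metrics.} Class. Quantum Grav. \textbf{29} (2012), 145001.

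\bibitem{DM}\textsc{De Filippis, C. and Mingione, G.}, \emph{Light rays of Lorentzian graphs and the Born--Infeld model.} arXiv:2609.25449 (2026).

\bibitem{F}\textsc{Freud, P.}, \emph{\"Uber die Ausdr\"ucke der Gesamtenergie und des Gesamtimpulses eines materiellen Systems in der allgemeinen Relativit\"atstheorie.} Ann. of Math. \textbf{40} (1939), 417--419.

\bibitem{G}\textsc{Gerhardt, C.}, \emph{H-surfaces in Lorentzian manifolds.} Commun. Math. Phys. \textbf{89} (1983), 523--553.

\bibitem{GT}\textsc{Gilbarg, D. and Trudinger, N.}, \emph{Elliptic partial differential equations of second order.} Second Edition, Springer, 2001.

\bibitem{H}\textsc{Haarala, A.}, \emph{The electrostatic Born--Infeld equations with integrable charge densities.} arXiv:2006.08208 (2020).

\bibitem{HE}\textsc{Hawking, S. W. and Ellis, G. F. R.}, \emph{The large scale structure of space-time.} Cambridge University Press, 1973.

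\bibitem{LLS}\textsc{Lange, C., Lytchak, A. and S\"amann, C.}, \emph{Lorentz meets Lipschitz.} Adv. Theor. Math. Phys. \textbf{25} (2021), 2141--2170.

\bibitem{MM}\textsc{Maniscalco, L. and Mari, L.}, \emph{Prescribing the mean curvature of an achronal hypersurface as a measure: the case of 3D spacetimes.} arXiv:2512.17670 (2025).

\end{thebibliography}
\end{document}
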